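\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\renewcommand{\d}{\,{\rm d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Strichartz estimates without dispersion]{Strichartz estimates without dispersion and a comparison principle for convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{42B10, 35Q41, 35J96, 52A20}
\keywords{Fourier restriction, Strichartz estimates, convex hypersurfaces, Monge--Amp\`ere equation.}

\begin{abstract}
We characterize the $L^2$ Fourier extension and Strichartz inequalities for convex hypersurfaces which are quasisymmetric, and possibly not of class $C^2$. In every dimension, and up to and including the Keel--Tao endpoint, the optimal constant is comparable to the lower bound given by Knapp's example. This yields a comparison principle for convex perturbations which does not require even exponents. It also shows that the Stein--Tomas theorem holds whenever the Gaussian curvature is pinched between two positive constants. The decay estimate behind the classical proofs is false in this generality.
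\end{abstract}

\maketitle

\section{Introduction}

Given a convex function $\psi:\R^d\to\R$, consider the extension operator of its graph,
$$\E_\psi f(t,x)=\int_{\R^d}e^{i(x\cdot\xi-t\psi(\xi))}f(\xi)\d\xi,$$
and let ${\bf S}_{q,r}(\psi)\in(0,\infty]$ be the optimal constant in the Strichartz inequality
$$\|\E_\psi f\|_{L^q_tL^r_x(\R\times\R^d)}\leq{\bf S}_{q,r}(\psi)\|f\|_{L^2(\R^d)},$$
for compactly supported $f$. One expects that bending the graph further can only improve this inequality, however irregular the bending may be.

Oliveira e Silva and Quilodr\'an \cite{OSQ18,OSQ20} confirmed this for convex perturbations of the paraboloid when $d\in\{1,2\}$ and $q=r=2+\frac4d$, by means of a pointwise comparison of convolution measures. Their comparison holds in all dimensions, but it controls the $L^{2+4/d}$ norm only when $2+\frac4d$ is an even integer. For $d\geq3$, the standard route is the decay of the Fourier transform of the surface-carried measure, and this route is closed: arbitrarily small $C^2$ perturbations of the paraboloid can reduce the rate of decay from $|t|^{-d/2}$ to $|t|^{-1}$, see Remark \ref{rem:decay}. Our aim is to show that the Strichartz inequalities survive this loss.

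\medskip
We need two definitions. For a convex $C^1$ function $\psi$ on a convex open set $\Omega\subset\R^d$, write
$$D_\psi(\eta,\xi)=\psi(\eta)-\psi(\xi)-\nabla\psi(\xi)\cdot(\eta-\xi),\qquad S_\psi(\xi,h)=\{\eta\in\Omega:D_\psi(\eta,\xi)\leq h\}.$$
The sets $S_\psi(\xi,h)$ are the {\it sections} of $\psi$. For $a>0$, the {\it Knapp constant} of $\psi$ is
$${\bf K}_a(\psi)=\sup_{\xi\in\Omega,\,h>0}h^{-a}|S_\psi(\xi,h)|.$$
Given $\kappa\geq1$, we call $\psi$ {\it $\kappa$-quasisymmetric} if it is convex, $C^1$, and
\begin{equation}\label{eq:QS}
D_\psi(\eta,\xi)\leq\kappa D_\psi(\xi,\eta),\text{ for every }\xi,\eta\in\Omega.
\end{equation}
Throughout, the exponents satisfy
\begin{equation}\label{eq:exp}
2\leq q<\infty,\qquad 2<r<\infty,\qquad \gamma:=\frac12-\frac1r,\qquad a:=\frac1{q\gamma}.
\end{equation}
The Schr\"odinger admissible pairs are those with $a=d/2$. Our main result is the following.

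\begin{theorem}\label{thm:main}
Let $d\geq1$, assume \eqref{eq:exp}, and let $\psi:\R^d\to\R$ be $\kappa$-quasisymmetric. Then
\begin{equation}\label{eq:main}
c\,{\bf K}_a(\psi)^\gamma\leq{\bf S}_{q,r}(\psi)\leq C\,{\bf K}_a(\psi)^\gamma,
\end{equation}
where $c=c(d)>0$ and $C=C(d,\kappa,q,r)$. The lower bound holds for every convex $C^1$ function.
\end{theorem}

\noindent Thus Knapp's example is the only obstruction. There is no $\varepsilon$-loss, and the endpoint $q=2$ is included.

Condition \eqref{eq:QS} is preserved by sums and by affine changes of variables. It holds for convex polynomials, with $\kappa$ depending only on the degree, and for $|\cdot|^2+\phi$ whenever $\phi$ is convex with bounded Hessian. It does not force the Hessian to be bounded above or below, and the Hessian may even be a singular measure. In the theory of the Monge--Amp\`ere equation, \eqref{eq:QS} is a form of the engulfing property of sections, which holds whenever the Monge--Amp\`ere measure is doubling \cite{Ca91,FM04,GH00}. The name is taken from Benoist \cite{Be03}, who used a closely related local condition to characterize Gromov hyperbolic Hilbert geometries.

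As a first application we obtain a comparison principle, in which the paraboloid may be replaced by any convex graph, and a Strichartz theorem which assumes nothing beyond bounds on the Hessian determinant.

\begin{theorem}\label{thm:comparison}
Let $d\geq1$ and assume \eqref{eq:exp}.
\begin{itemize}
\item[(a)] If $\psi_0,\phi:\R^d\to\R$ are convex and $\psi_0+\phi$ is $\kappa$-quasisymmetric, then
$${\bf S}_{q,r}(\psi_0+\phi)\leq C(d,\kappa,q,r)\,{\bf S}_{q,r}(\psi_0).$$
\item[(b)] Let $\psi\in C^1(\R^d)$ be convex, with $0<\mu_0\leq\det\nabla^2\psi\leq\mu_1$ in the sense of Alexandrov. If $\frac2q+\frac dr=\frac d2$, then
$${\bf S}_{q,r}(\psi)\leq C(d,\mu_1/\mu_0,q,r)\,\mu_0^{-\gamma/2}.$$
\end{itemize}
\end{theorem}

\noindent The hypothesis in (b) means that $\mu_0|E|\leq|\nabla\psi(E)|\leq\mu_1|E|$ for all Borel sets $E$. Solutions of such inequalities can have unbounded second derivatives \cite{Wa95}.

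Our second application concerns the boundary $\Sigma$ of a convex body in $\R^{d+1}$, equipped with surface measure $\sigma$. If $\Sigma$ is $C^1$ and $P\in\Sigma$, we denote by $T_P$ the tangent hyperplane at $P$, and set $\mathcal C(P,h)=\{Q\in\Sigma:\dist(Q,T_P)\leq h\}$.

\begin{theorem}\label{thm:closed}
Let $\Sigma\subset\R^{d+1}$ be the $C^1$ boundary of a convex body.
\begin{itemize}
\item[(a)] Suppose that $\dist(Q,T_P)\leq\kappa\dist(P,T_Q)$ for all $P,Q\in\Sigma$, and let $2<p<\infty$. Then the inequality
\begin{equation}\label{eq:ST}
\|\widehat{f\sigma}\|_{L^p(\R^{d+1})}\leq C\|f\|_{L^2(\sigma)}
\end{equation}
holds if and only if $\sup_{P\in\Sigma,\,h>0}h^{-2/(p-2)}\sigma(\mathcal C(P,h))<\infty$.
\item[(b)] Suppose that $\Sigma$ is strictly convex and that its Gaussian curvature, in the sense of Alexandrov, lies between two positive constants. Then \eqref{eq:ST} holds for $p=2+\frac4d$.
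\end{itemize}
\end{theorem}

\noindent In (b), the curvature hypothesis means that the Gauss image of each Borel set $E\subset\Sigma$ has measure comparable to $\sigma(E)$.

\medskip
For smooth hypersurfaces, part (b) is the theorem of Stein and Tomas \cite{St93,To75}. The Strichartz inequalities for the paraboloid go back to \cite{St77}, and the endpoint is due to Keel and Tao \cite{KT98}. For smooth convex hypersurfaces of finite line type, part (a) follows from the decay estimate of Bruna, Nagel and Wainger \cite{BNW88} together with Greenleaf's theorem \cite{Gr81}; see Iosevich \cite{Io99}, and \cite{IL00} for the role of Knapp's example. All these arguments start from optimal Fourier decay.

Uniform estimates for convex hypersurfaces are predicted by the affine restriction problem, studied by Sj\"olin \cite{Sj74} in the plane and by Carbery, Kenig and Ziesler \cite{CKZ07,CZ02} in higher dimensions. Theorem \ref{thm:comparison}(b) gives the conjectured endpoint $L^2$ estimate, in every dimension, for entire convex graphs with pinched Hessian determinant.

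Our proof approximates the symbol at a scale which depends on time. This is in the spirit of the work of Smith \cite{Sm98} and Tataru \cite{Ta01} on rough coefficients, but the error is handled differently. We approximate $\lambda$ times more accurately than the time scale requires. The approximation then disperses, with a loss which is polynomial in $\lambda$. The error is bounded by $\lambda^{-1}$ times the square of the {\it unknown} Strichartz constant, and is absorbed. The summation over scales uses the atomic decomposition of Keel and Tao \cite{KT98}.

Two questions are left open. First, we do not compute optimal constants. Those in the diagonal case are unknown even for the paraboloid when $d\geq3$; see \cite{GNOS26} for the current state of that problem. Second, we do not remove hypothesis \eqref{eq:QS}. In particular, Theorem \ref{thm:comparison}(a) does not cover every convex perturbation of the paraboloid.

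\medskip
{\bf Overview.} In \S\ref{ssec:abstract} we deduce Strichartz inequalities from an approximate form of the dispersive estimate. In \S\ref{ssec:geometry} we verify this hypothesis for quasisymmetric symbols and prove Theorem \ref{thm:main}. Theorems \ref{thm:comparison} and \ref{thm:closed} are proved in \S\ref{sec:applications}.

\medskip
{\bf Notation.} We write $\|F\|_{q,r}$ for the $L^q_tL^r_x$ norm, and $\widehat F(t,\xi)=\int e^{-ix\cdot\xi}F(t,x)\d x$. Primes on exponents denote H\"older conjugates, and $\mathbb B$ is the closed unit ball of $\R^d$. The symbol $X\lesssim Y$ means $X\leq CY$, where $C$ depends only on the parameters allowed in the statement being proved.

\section{The Knapp condition for quasisymmetric symbols}

\subsection{Strichartz estimates from approximate dispersion}\label{ssec:abstract}
Convexity plays no role in this subsection.

\begin{proposition}\label{prop:abstract}
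Assume \eqref{eq:exp}. Let $Z\subset\R^d$ be compact, let $\psi:Z\to\R$ be continuous, and let $w:\R^d\to[0,1]$ be measurable and vanish outside $Z$. Let $A,B\geq1$ and $K>0$. Suppose that, for every $T>0$ and $\lambda\geq1$, there exists a measurable function $m=m_{T,\lambda}(t,\xi)$, of class $C^2$ in $t$, such that for $T/2\leq|t|\leq2T$,
\begin{align}
|\partial_t^k(m(t,\xi)-1)|&\leq A\lambda^{-1}T^{-k},&&\xi\in Z,\ k=0,1,2,\label{eq:H1}\\
\Big|\int e^{i(x\cdot\xi-t\psi(\xi))}m(t,\xi)w(\xi)^2\d\xi\Big|&\leq AK\lambda^BT^{-a},&&x\in\R^d.\label{eq:H2}
\end{align}
Then $\|\E_\psi(wf)\|_{q,r}\leq C(d,q,r,A,B)K^\gamma\|f\|_{L^2}$, for every $f\in L^2(\R^d)$.
\end{proposition}

\begin{proof}
Replacing $\psi$ by $K^{1/a}\psi$ and rescaling time, we may assume that $K=1$. Fix a bounded interval $I$, write $\E f=\E_\psi(wf)$, and let $M$ be the norm of $\E:L^2\to L^q_t(I;L^r_x)$. Since $Z$ is compact, $M<\infty$ by the Hausdorff--Young inequality. It suffices to bound $M$ independently of $I$, and we may assume that $M\geq1$.

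All functions $F,G$ below are supported in $I\times\R^d$, and are finite linear combinations of indicator functions of bounded boxes. The adjoint $\E^*F(\xi)=w(\xi)\int e^{is\psi(\xi)}\widehat F(s,\xi)\d s$ satisfies
\begin{equation}\label{eq:adjoint}
\|\E^*F\|_{L^2}\leq M\|F\|_{q',r'},\qquad\|\E^*F\|_{L^2}\lesssim\|F\|_{1,2}.
\end{equation}
Given $b=b(t,\xi)$, define
$$\B[b](F,G)=\iiint b(t-s,\xi)e^{-i(t-s)\psi(\xi)}w(\xi)^2\widehat F(s,\xi)\overline{\widehat G(t,\xi)}\d\xi\d s\d t.$$
Choose a smooth $\beta\geq0$ with compact support in $\{\frac12<|t|<2\}$ such that $\sum_{n\in\Z}\beta(2^{-n}t)=1$ for $t\neq0$. Set $\beta_T=\beta(\cdot/T)$ and $\B_T=\B[\beta_T]$. Then
\begin{equation}\label{eq:sum}
\|\E^*F\|_{L^2}^2=\sum_{n\in\Z}\B_{2^n}(F,F).
\end{equation}

\smallskip
{\it Step 1: Small symbols.} Suppose that $b$ is $C^2$ in $t$, vanishes for $|t|\geq2T$, and satisfies $|\partial_t^kb|\leq\varepsilon T^{-k}$ for $k=0,1,2$ and $\xi\in Z$. Then
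$$b(t,\xi)=\int\widetilde b(\tau,\xi)e^{-it\tau}\d\tau,\qquad|\widetilde b(\tau,\xi)|\lesssim\varepsilon T(1+T|\tau|)^{-2}.$$
Writing $F_\tau(s,x)=e^{is\tau}F(s,x)$, we have
$$\B[b](F,G)=\iint\widetilde b(\tau,\xi)\,\E^*F_\tau(\xi)\,\overline{\E^*G_\tau(\xi)}\d\xi\d\tau.$$
Consequently,
\begin{equation}\label{eq:small}
|\B[b](F,G)|\lesssim\varepsilon\sup_\tau\|\E^*F_\tau\|_{L^2}\|\E^*G_\tau\|_{L^2}\leq\varepsilon M^2\|F\|_{q',r'}\|G\|_{q',r'}.
\end{equation}

Now partition $\R$ into intervals $I_k$ of length $T$, and let $I_k^*$ be the concentric interval of length $5T$. Then $\B_T(F,G)=\sum_k\B_T(F1_{I_k},G1_{I_k^*})$. To each term we apply the first inequality in \eqref{eq:small}, both bounds in \eqref{eq:adjoint}, and H\"older's inequality on $I_k$. Since $q'\leq2$, the Cauchy--Schwarz inequality in $k$ gives
\begin{equation}\label{eq:energy}
|\B_T(F,G)|\lesssim MT^{1/q}\|F\|_{q',2}\|G\|_{q',r'}.
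\end{equation}
The same holds with the roles of $F$ and $G$ exchanged.

\smallskip
{\it Step 2: Using the approximation.} Given $\lambda\geq1$, split $\B_T=\B[\beta_Tm]+\B[\beta_T(1-m)]$. By \eqref{eq:H2}, the first form has a kernel of size $O(\lambda^BT^{-a})$ supported where $|t-s|\leq2T$, and we apply Young's inequality in time. By \eqref{eq:H1}, the second form satisfies \eqref{eq:small} with $\varepsilon\lesssim\lambda^{-1}$. Hence
\begin{equation}\label{eq:split}
|\B_T(F,G)|\lesssim\lambda^BT^{\frac2q-a}\|F\|_{q',1}\|G\|_{q',1}+\lambda^{-1}M^2\|F\|_{q',r'}\|G\|_{q',r'}.
\end{equation}

\smallskip
{\it Step 3: Atoms.} Let $F^*(t,\cdot)$ be the decreasing rearrangement of $|F(t,\cdot)|$. For $j\in\Z$, put
$$F_j=F\,1_{\{F^*(t,2^j)<|F|\leq F^*(t,2^{j-1})\}},\qquad c_j(t)=2^{j/r'}F^*(t,2^{j-1}).$$
Then $F=\sum_jF_j$, with finitely many nonzero terms. The function $F_j(t,\cdot)$ is bounded by $2^{-j/r'}c_j(t)$ and lives on a set of measure at most $2^j$. With $\alpha_j=\|c_j\|_{L^{q'}}$, it follows that
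\begin{equation}\label{eq:atoms}
\|F_j\|_{q',1}\leq2^{j/r}\alpha_j,\qquad\|F_j\|_{q',r'}\leq\alpha_j,\qquad\|F_j\|_{q',2}\leq2^{-j\gamma}\alpha_j.
\end{equation}
Moreover $\sum_jc_j(t)^{r'}\leq4\|F(t,\cdot)\|_{L^{r'}}^{r'}$. Since $q',r'\leq2$, Minkowski's inequality yields
\begin{equation}\label{eq:alpha}
\sum_j\alpha_j^2\lesssim\|F\|_{q',r'}^2.
\end{equation}

Let $T=2^n$, $u=j-an$ and $v=l-an$. Recall that $\frac1q=a\gamma$, so that $\frac2q-a=-\frac{2a}r$. From \eqref{eq:energy}, \eqref{eq:split} and \eqref{eq:atoms},
\begin{align}
|\B_T(F_j,F_l)|&\lesssim M2^{-\gamma\max(u,v)}\alpha_j\alpha_l,\label{eq:one}\\
|\B_T(F_j,F_l)|&\lesssim\big(\lambda^B2^{(u+v)/r}+\lambda^{-1}M^2\big)\alpha_j\alpha_l.\label{eq:two}
\end{align}
Let $\delta=1/(B+1)\leq\frac12$. If $M^2\geq2^{(u+v)/r}$, we choose $\lambda=(M^22^{-(u+v)/r})^\delta$ in \eqref{eq:two}. Otherwise, we use the bound $M^2\alpha_j\alpha_l$ provided by \eqref{eq:small}. In both cases,
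\begin{equation}\label{eq:three}
|\B_T(F_j,F_l)|\lesssim M^{2-2\delta}2^{\delta(u+v)/r}\alpha_j\alpha_l.
\end{equation}

Suppose, by symmetry, that $u\geq v$. If $u\geq|v|/2$, then $|u|+|v|\leq3u$, and we use \eqref{eq:one} together with $M\leq M^{2-2\delta}$. If $u<|v|/2$, then $v<0$ and $|u|+|v|\leq-4(u+v)$, and we use \eqref{eq:three}. With $\varepsilon_0=\min(\frac\gamma3,\frac\delta{4r})$, we conclude that
$$|\B_{2^n}(F_j,F_l)|\lesssim M^{2-2\delta}2^{-\varepsilon_0(|j-an|+|l-an|)}\alpha_j\alpha_l.$$

\smallskip
{\it Step 4: Absorption.} By \eqref{eq:sum}, Schur's test and \eqref{eq:alpha},
$$\|\E^*F\|_{L^2}^2\lesssim M^{2-2\delta}\sum_n\Big(\sum_j2^{-\varepsilon_0|j-an|}\alpha_j\Big)^2\lesssim M^{2-2\delta}\|F\|_{q',r'}^2.$$
By density and duality, $M^2\lesssim M^{2-2\delta}$. As $M$ is finite, $M\lesssim1$.
\end{proof}

\subsection{Piecewise affine approximation of a convex symbol}\label{ssec:geometry}
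In this subsection $\Omega=\{|\xi|<2\}$ and $Z=\{|\xi|\leq\frac32\}$. The function $\psi:\Omega\to\R$ is $\kappa$-quasisymmetric, and $D=D_\psi$. Fix $h>0$. For $\xi\in\Omega$, define
\begin{gather*}
\Delta(\xi,v)=\psi(\xi+v)+\psi(\xi-v)-2\psi(\xi)=D(\xi+v,\xi)+D(\xi-v,\xi),\\
B_\xi=\{v\in\R^d:\xi\pm v\in\Omega,\ \Delta(\xi,v)\leq h\}.
\end{gather*}
The set $B_\xi$, a variant of the regions introduced by Macbeath \cite{Ma52}, is a symmetric convex neighborhood of the origin contained in $2\mathbb B$. Let $\|\cdot\|_\xi$ be the associated norm, and let $\|x\|_\xi^*=\sup_{v\in B_\xi}|x\cdot v|$ be the dual norm.

We begin with a Whitney-type construction, compare \cite[\S1.4]{Ho90}, which uses only convexity.

\begin{lemma}\label{lem:partition}
There exist $c=c(d)\in(0,1)$, finitely many points $\xi_j\in Z$, and smooth functions $\varphi_j\geq0$ with the following properties, where $B_j=B_{\xi_j}$.
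\begin{itemize}
\item[(a)] The sets $\xi_j+cB_j$ are pairwise disjoint.
\item[(b)] $\sum_j\varphi_j=1$ on $Z$, and $\varphi_j$ is supported in $\xi_j+B_j$.
\item[(c)] $|(v\cdot\nabla)^k\varphi_j|\leq C(d,k)$, for every $v\in B_j$ and $k\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta=\xi+u$, and suppose that $\|u\|_\xi,\|v\|_\xi<\frac14$. Then $2(u\pm v)\in B_\xi$, so that $\eta\pm v\in\Omega$ and $D(\eta\pm v,\xi)\leq h/2$ by convexity. Therefore
$$\Delta(\eta,v)=D(\eta+v,\xi)+D(\eta-v,\xi)-2D(\eta,\xi)\leq h.$$
This shows that $\|\cdot\|_\eta\leq4\|\cdot\|_\xi$ whenever $\|\eta-\xi\|_\xi<\frac14$. Applying this statement twice, we get
\begin{equation}\label{eq:slow}
\tfrac14\|\cdot\|_\xi\leq\|\cdot\|_\eta\leq4\|\cdot\|_\xi,\text{ whenever }\|\eta-\xi\|_\xi<\tfrac1{16}.
\end{equation}

For small $c$, choose a maximal family $\{\xi_j\}\subset Z$ satisfying (a). It is finite because the sets $B_\xi$, $\xi\in Z$, contain a common ball. If $\xi\in Z$, then $\xi+cB_\xi$ meets some $\xi_j+cB_j$, and \eqref{eq:slow} gives $\|\xi-\xi_j\|_{\xi_j}\leq17c$.

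By John's theorem, if $c=c(d)$ is small enough, there exist smooth functions $0\leq\chi_j\leq1$ which obey the bounds in (c), equal $1$ where $\|\xi-\xi_j\|_{\xi_j}\leq17c$, and are supported in $U_j=\{\xi:\|\xi-\xi_j\|_{\xi_j}<\frac1{16}\}$. If $\xi\in U_j$, then by \eqref{eq:slow} the set $\xi_j+cB_j$ lies in $\xi+B_\xi$ and has measure at least $(c/4)^d|B_\xi|$. Thus each point belongs to a bounded number of the sets $U_j$, and the corresponding norms are comparable. The functions $\varphi_j=\chi_j\prod_{i<j}(1-\chi_i)$ have the required properties.
\end{proof}

Quasisymmetry enters only through the next lemma. Convexity alone would give it with exponent $1$, which is not enough for our purposes.

\begin{lemma}\label{lem:superlinear}
If $\xi,\eta\in Z$ and $L=\|\eta-\xi\|_\xi>12$, then $D(\eta,\xi)\geq c(\kappa)hL^{1+1/\kappa}$.
\end{lemma}

\begin{proof}
If $\xi,\xi+v\in\Omega$ and $g(s)=D(\xi+sv,\xi)$, then $sg'(s)=g(s)+D(\xi,\xi+sv)$. By \eqref{eq:QS}, we have $(1+\kappa^{-1})g\leq sg'\leq(1+\kappa)g$. Hence
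\begin{equation}\label{eq:growth}
s^{1+\kappa}D(\xi+v,\xi)\leq D(\xi+sv,\xi)\leq s^{1+1/\kappa}D(\xi+v,\xi),\qquad0<s\leq1.
\end{equation}
If also $\xi-v\in\Omega$, then
$$D(\xi-v,\xi+v)-D(\xi-v,\xi)=D(\xi,\xi+v)+(\nabla\psi(\xi+v)-\nabla\psi(\xi))\cdot v\geq0.$$
Using \eqref{eq:growth} with base point $\xi+v$, and then \eqref{eq:QS}, we obtain
$$D(\xi-v,\xi)\leq D(\xi-v,\xi+v)\leq2^{1+\kappa}D(\xi,\xi+v)\leq2^{1+\kappa}\kappa D(\xi+v,\xi).$$
In particular, $\Delta(\xi,v)\lesssim D(\xi+v,\xi)$.

Now take $v=2(\eta-\xi)/L$. Then $|v|<\frac12$, so $\xi\pm v\in\Omega$. Since $\|v\|_\xi=2$, we must have $\Delta(\xi,v)>h$, and so $D(\xi+v,\xi)\gtrsim h$. The upper bound in \eqref{eq:growth}, applied to the vector $\eta-\xi$ with $s=2/L$, finishes the proof.
\end{proof}

We can now establish a local version of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:local}
Assume \eqref{eq:exp}, and let $\psi$ be $\kappa$-quasisymmetric on an open ball $\Omega\subset\R^d$. If $f$ is supported in the concentric ball of half the radius, then
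$$\|\E_\psi f\|_{q,r}\leq C(d,\kappa,q,r)\,{\bf K}_a(\psi)^\gamma\|f\|_{L^2}.$$
\end{proposition}

\begin{proof}
The inequality is invariant under translations and dilations, so we may take $\Omega=\{|\xi|<2\}$. We may also assume that $K={\bf K}_a(\psi)$ is finite. Fix a smooth function $0\leq w\leq1$, supported in $Z$ and equal to $1$ on $\mathbb B$. It suffices to verify the hypotheses of Proposition \ref{prop:abstract}.

Given $T>0$ and $\lambda\geq1$, apply Lemma \ref{lem:partition} with $h=(\lambda T)^{-1}$. Write $y_j=\nabla\psi(\xi_j)$, and define
$$m(t,\xi)=\sum_j\varphi_j(\xi)e^{itD(\xi,\xi_j)}.$$
Since $0\leq D(\cdot,\xi_j)\leq h$ on the support of $\varphi_j$, condition \eqref{eq:H1} holds with $A=2$.

We turn to \eqref{eq:H2}. Fix $x\in\R^d$ and $T/2\leq|t|\leq2T$. The function $\psi-D(\cdot,\xi_j)$ is affine, with gradient $y_j$. Integrating by parts along vectors of $B_j\subset2\mathbb B$, and using Lemma \ref{lem:partition}(c), we find for every $N$ that
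\begin{equation}\label{eq:packets}
\Big|\int e^{i(x\cdot\xi-t\psi(\xi))}m(t,\xi)w(\xi)^2\d\xi\Big|\leq C_N\sum_j|B_j|\big(1+\|x-ty_j\|_{\xi_j}^*\big)^{-N}.
\end{equation}
For $\rho\geq1$, let $J_\rho=\{j:\|x-ty_j\|^*_{\xi_j}\leq\rho\}$. We claim that
\begin{equation}\label{eq:claim}
\sum_{j\in J_\rho}|B_j|\lesssim K\big((\rho\lambda)^{1+\kappa}h\big)^a.
\end{equation}

Let $i,j\in J_\rho$, and set $v=\xi_j-\xi_i$ and $L=\max(\|v\|_{\xi_i},\|v\|_{\xi_j})$. Since $t(y_j-y_i)=(x-ty_i)-(x-ty_j)$, we have
$$D(\xi_j,\xi_i)+D(\xi_i,\xi_j)=(y_j-y_i)\cdot v\leq\frac{2\rho L}{|t|}\leq4\rho\lambda hL.$$
If $L>12$, then the left-hand side is $\gtrsim hL^{1+1/\kappa}$ by Lemma \ref{lem:superlinear}. In any case $L\lesssim(\rho\lambda)^\kappa$, and therefore $D(\xi_j,\xi_i)\lesssim(\rho\lambda)^{1+\kappa}h$. For $u\in B_j$, it follows that
$$D(\xi_j+u,\xi_i)\leq D(\xi_j+u,\xi_i)+D(\xi_j-u,\xi_i)=2D(\xi_j,\xi_i)+\Delta(\xi_j,u)\lesssim(\rho\lambda)^{1+\kappa}h.$$
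Fixing $i$, we see that the disjoint sets $\xi_j+cB_j$, $j\in J_\rho$, all lie in the single section $S_\psi(\xi_i,C(\rho\lambda)^{1+\kappa}h)$. This proves \eqref{eq:claim}.

Take $N>(1+\kappa)a$ and sum over dyadic values of $\rho$. The right-hand side of \eqref{eq:packets} is then
$$\lesssim K\lambda^{(1+\kappa)a}h^a=K\lambda^{\kappa a}T^{-a}.$$
Thus \eqref{eq:H2} holds with $B=\max(1,\kappa a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Restricting $\psi$ to a ball does not increase $\kappa$ or ${\bf K}_a$. The upper bound therefore follows from Proposition \ref{prop:local}, applied on a large ball.

The lower bound is Knapp's example. Let $\Pi\subset S_\psi(\xi,h)$ be a parallelepiped with center $\xi_0$, and let $f=1_\Pi$. Suppose that $|t|\leq(2h)^{-1}$, and that
$$|(x-t\nabla\psi(\xi))\cdot(\eta-\xi_0)|\leq\tfrac12,\text{ for every }\eta\in\Pi.$$
For each $t$, this holds on a set of $x$ of measure $c(d)|\Pi|^{-1}$. At such points the phase $\eta\mapsto x\cdot\eta-t\psi(\eta)$ stays within distance $1$ of a constant on $\Pi$, and so $|\E_\psi f(t,x)|\geq|\Pi|/2$. Hence
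$${\bf S}_{q,r}(\psi)\geq c(d)h^{-1/q}|\Pi|^{\gamma}=c(d)(h^{-a}|\Pi|)^\gamma.$$
By John's theorem, the supremum of $|\Pi|$ is at least a dimensional multiple of $|S_\psi(\xi,h)|$. This gives the lower bound in \eqref{eq:main}, without any use of \eqref{eq:QS}.
\end{proof}

\section{Convex perturbations and curvature bounds}\label{sec:applications}

The following facts are part of Caffarelli's theory of sections \cite{Ca91,GH00}. We include the short proof in the form that we need.

\begin{lemma}\label{lem:MA}
Let $\psi\in C^1(\Omega)$ be convex, with $0<\mu_0\leq\det\nabla^2\psi\leq\mu_1$ in the sense of Alexandrov.
\begin{itemize}
\item[(a)] $|S_\psi(\xi,h)|\leq C(d)\mu_0^{-1/2}h^{d/2}$, for every $\xi\in\Omega$ and $h>0$.
\item[(b)] If $S_\psi(\xi,2h)$ is compact and $D_\psi(\eta,\xi)\leq h$, then $D_\psi(\xi,\eta)\leq C(d)(\mu_1/\mu_0)h$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\xi_0\in\R^d$ and an invertible matrix $A$, let $u(z)=h^{-1}D_\psi(\xi_0+Az,\xi)$. For Borel sets $E$ in the domain of $u$,
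\begin{equation}\label{eq:rescaledMA}
\mu_0(\det A)^2h^{-d}|E|\leq|\nabla u(E)|\leq\mu_1(\det A)^2h^{-d}|E|.
\end{equation}
If $\xi_0+A\mathbb B\subset S_\psi(\xi,h)$, then $0\leq u\leq1$ on $\mathbb B$, and so $|\nabla u|\leq2$ on $\frac12\mathbb B$. From \eqref{eq:rescaledMA} we get $(\det A)^2\lesssim h^d/\mu_0$, and (a) follows by John's theorem.

For (b), choose $\xi_0$ and $A$ so that the set $S=A^{-1}(S_\psi(\xi,2h)-\xi_0)$ satisfies $\mathbb B\subset S\subset d\,\mathbb B$. Then $u=2$ on $\partial S$, and $|\nabla u(S)|\lesssim\mu_1/\mu_0$ by (a) and \eqref{eq:rescaledMA}. Alexandrov's maximum principle \cite[Theorem 1.4.2]{Gu01} states that
$$(2-u(z))^d\leq C(d)(\operatorname{diam}S)^{d-1}\dist(z,\partial S)\,|\nabla u(S)|,\qquad z\in S.$$
Let $z_\xi,z_\eta\in S$ correspond to $\xi,\eta$. Since $u(z_\eta)\leq1$, we obtain $\dist(z_\eta,\partial S)\gtrsim\mu_0/\mu_1$. By convexity, $|\nabla u(z_\eta)|\lesssim\mu_1/\mu_0$. Finally,
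$$D_\psi(\xi,\eta)\leq(\nabla\psi(\eta)-\nabla\psi(\xi))\cdot(\eta-\xi)=h\nabla u(z_\eta)\cdot(z_\eta-z_\xi)\lesssim(\mu_1/\mu_0)h.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
For (a), let $\psi=\psi_0+\phi$. The subdifferential of $\psi$ is the sum of those of $\psi_0$ and $\phi$, so both summands are $C^1$. Since $D_\psi=D_{\psi_0}+D_\phi\geq D_{\psi_0}$, each section of $\psi$ is contained in the corresponding section of $\psi_0$. Thus ${\bf K}_a(\psi)\leq{\bf K}_a(\psi_0)$. Now apply the upper bound in \eqref{eq:main} to $\psi$, and the lower bound to $\psi_0$.

For (b), Lemma \ref{lem:MA}(a) gives ${\bf K}_{d/2}(\psi)\lesssim\mu_0^{-1/2}$. The sections are closed convex sets with nonempty interior and finite measure, and hence they are compact. Letting $h\downarrow D_\psi(\eta,\xi)$ in Lemma \ref{lem:MA}(b), we see that $\psi$ is $\kappa$-quasisymmetric with $\kappa\lesssim\mu_1/\mu_0$. The conclusion follows from Theorem \ref{thm:main}.
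\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Near each of its points, $\Sigma$ is, after a rotation, the graph of a convex $C^1$ function $\psi$ on an open ball $\Omega$, with $|\nabla\psi|\leq1$. On such a chart $\sigma$ is comparable to Lebesgue measure. If $P,Q\in\Sigma$ lie above $\xi,\eta\in\Omega$, then
\begin{equation}\label{eq:chart}
\dist(Q,T_P)\leq D_\psi(\eta,\xi)\leq\sqrt2\dist(Q,T_P).
\end{equation}
By compactness, it suffices to prove \eqref{eq:ST} for functions supported near a given point. We use Proposition \ref{prop:local} with $q=r=p$, in which case $a=2/(p-2)$.

In case (a), \eqref{eq:chart} shows that $\psi$ is $\sqrt2\kappa$-quasisymmetric, and that the condition on the caps implies ${\bf K}_a(\psi)<\infty$. This proves sufficiency.

For necessity, let $\mathcal C=\mathcal C(P,h)$, and let $\Gamma$ be the part of the convex body within distance $h$ of $T_P$. The sets $\Gamma$ and $\mathcal C$ have the same orthogonal projection onto $T_P$, and so $|\Gamma|\leq h\sigma(\mathcal C)$. By John's theorem, $\Gamma$ lies in a parallelepiped of comparable volume. For $f=1_{\mathcal C}$, it follows that $|\widehat{f\sigma}|\geq\sigma(\mathcal C)/2$ on a set of measure $\gtrsim(h\sigma(\mathcal C))^{-1}$. Then \eqref{eq:ST} forces $\sigma(\mathcal C)^{\frac12-\frac1p}\lesssim h^{1/p}$, which is the stated condition.

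In case (b), the function $\psi$ satisfies the hypotheses of Lemma \ref{lem:MA}. By strict convexity and continuity, there exist $h_0>0$ and a smaller concentric ball $\Omega'$ such that $S_\psi(\xi,2h_0)$ is compact and $D_\psi(\eta,\xi)<h_0$, for all $\xi,\eta\in\Omega'$. The lemma shows that $\psi|_{\Omega'}$ is quasisymmetric, and that ${\bf K}_{d/2}(\psi|_{\Omega'})<\infty$. Proposition \ref{prop:local} applies with $p=2+\frac4d$.
\end{proof}

\begin{remark}\label{rem:decay}
We verify that the dispersive estimate fails under the hypotheses of our theorems. Let $d\geq3$, and fix a nonzero smooth function $\chi\geq0$ with compact support in $(\frac14,\frac12)$. For small $\varepsilon>0$ and $T\geq1$, define
$$G(\tau)=\tau+\varepsilon T^{-2}\chi(\tau)\cos(T\tau),\qquad\psi_T(\xi)=G^{-1}(|\xi|^2).$$
The function $\psi_T$ is smooth, and $\nabla^2\psi_T=2I+O(\varepsilon)$ uniformly in $T$ and $\xi$. Theorem \ref{thm:comparison} thus bounds ${\bf S}_{q,r}(\psi_T)$ uniformly in $T$, for all Schr\"odinger admissible pairs satisfying \eqref{eq:exp}.

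Let $w$ be a radial, smooth, compactly supported function which equals $1$ on $\mathbb B$. Polar coordinates and the substitution $|\xi|^2=G(\tau)$ give
\begin{align*}
\E_{\psi_T}w(T,0)-\E_{|\cdot|^2}w(T,0)&=c_d\int_{1/4}^{1/2}e^{-iT\tau}\big(G(\tau)^{\frac d2-1}G'(\tau)-\tau^{\frac d2-1}\big)\d\tau\\
&=\frac{ic_d\varepsilon}{2T}\int\chi(\tau)\tau^{\frac d2-1}\d\tau+O(T^{-2}),
\end{align*}
where $c_d>0$. Since $\E_{|\cdot|^2}w(T,0)=O(T^{-d/2})$, we conclude that $|\E_{\psi_T}w(T,0)|\gtrsim\varepsilon/T$ for large $T$. No uniform decay faster than $|t|^{-1}$ is available, and the Stein--Tomas argument applied with that rate reaches only $p\geq4$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Be03} Y. Benoist, {\it Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 97} (2003), 181--237.

\bibitem{BNW88} J. Bruna, A. Nagel and S. Wainger, {\it Convex hypersurfaces and Fourier transforms}, Ann. of Math. {\bf 127} (1988), 333--365.

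\bibitem{Ca91} L. Caffarelli, {\it Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. {\bf 44} (1991), 965--969.

\bibitem{CKZ07} A. Carbery, C. Kenig and S. Ziesler, {\it Restriction for flat surfaces of revolution in $\R^3$}, Proc. Amer. Math. Soc. {\bf 135} (2007), 1905--1914.

\bibitem{CZ02} A. Carbery and S. Ziesler, {\it Restriction and decay for flat hypersurfaces}, Publ. Mat. {\bf 46} (2002), 405--434.

\bibitem{FM04} L. Forzani and D. Maldonado, {\it Properties of the solutions to the Monge--Amp\`ere equation}, Nonlinear Anal. {\bf 57} (2004), 815--829.

\bibitem{GNOS26} F. Gon\c{c}alves, G. Negro and D. Oliveira e Silva, {\it Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schr\"odinger equation}, arXiv:2609.11644.

\bibitem{Gr81} A. Greenleaf, {\it Principal curvature and harmonic analysis}, Indiana Univ. Math. J. {\bf 30} (1981), 519--537.

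\bibitem{Gu01} C. Guti\'errez, {\it The Monge--Amp\`ere Equation}, Birkh\"auser, Boston, 2001.

\bibitem{GH00} C. Guti\'errez and Q. Huang, {\it Geometric properties of the sections of solutions to the Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. {\bf 352} (2000), 4381--4396.

\bibitem{Ho90} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, Berlin, 1990.

\bibitem{Io99} A. Iosevich, {\it Fourier transform, $L^2$ restriction theorem, and scaling}, Boll. Unione Mat. Ital. Sez. B {\bf 2} (1999), 383--387.

\bibitem{IL00} A. Iosevich and G. Lu, {\it Sharpness results and Knapp's homogeneity argument}, Canad. Math. Bull. {\bf 43} (2000), 63--68.

\bibitem{KT98} M. Keel and T. Tao, {\it Endpoint Strichartz estimates}, Amer. J. Math. {\bf 120} (1998), 955--980.

\bibitem{Ma52} A. M. Macbeath, {\it A theorem on non-homogeneous lattices}, Ann. of Math. {\bf 56} (1952), 269--293.

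\bibitem{OSQ18} D. Oliveira e Silva and R. Quilodr\'an, {\it On extremizers for Strichartz estimates for higher order Schr\"odinger equations}, Trans. Amer. Math. Soc. {\bf 370} (2018), 6871--6907.

\bibitem{OSQ20} D. Oliveira e Silva and R. Quilodr\'an, {\it A comparison principle for convolution measures with applications}, arXiv:1804.10463.

\bibitem{Sj74} P. Sj\"olin, {\it Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. {\bf 51} (1974), 169--182.

\bibitem{Sm98} H. Smith, {\it A parametrix construction for wave equations with $C^{1,1}$ coefficients}, Ann. Inst. Fourier {\bf 48} (1998), 797--835.

\bibitem{St93} E. M. Stein, {\it Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{St77} R. Strichartz, {\it Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. {\bf 44} (1977), 705--714.

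\bibitem{Ta01} D. Tataru, {\it Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients. II}, Amer. J. Math. {\bf 123} (2001), 385--423.

\bibitem{To75} P. Tomas, {\it A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. {\bf 81} (1975), 477--478.

\bibitem{Wa95} X.-J. Wang, {\it Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. {\bf 123} (1995), 841--845.

\end{thebibliography}

\end{document}
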